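# The optimal constant in the Boston–Shalev conjecture for large simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fulman and Guralnick proved that every sufficiently large transitive simple group has a proportion at least 0.016 of derangements. We show that the optimal asymptotic constant is $\prod_{i\ge1}(1-2^{-i})=0.2887\ldots$. Thus the bound $2/7$ suggested by Boston et al. has only finitely many exceptions. We also find the optimal asymptotic constants for regular semisimple derangements, and optimal bounds in terms of $k$ for the probability that an element of a classical group fixes a $k$-space.

## 1. Introduction

Let $G$ be a finite nonabelian simple group acting transitively on a set $\Gamma$ with $|\Gamma|>1$. Let $\delta=\delta(G,\Gamma)$ be the proportion of derangements in $G$. If $G$ is of Lie type, let $\rho=\rho(G,\Gamma)$ be the proportion of elements that are regular semisimple derangements.

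A *subspace action* of a classical group with natural module $V$ is its action on an orbit of totally singular or nondegenerate $k$-spaces, where $1\le k\le\frac12\dim V$. For linear groups all subspaces are totally singular. For orthogonal groups in characteristic 2 we count nonsingular points as nondegenerate. For even $q$ we regard $\Omega_{2n+1}(q)$ as $Sp_{2n}(q)$, and call its two actions on quadratic forms the *form actions*.

### Previous results

The main theorem of Fulman and Guralnick [FG17] makes two assertions about subspace actions.

1. $\rho$ is bounded away from zero. They obtain $\rho\ge0.016$ for large $|G|$.
2. $\delta\to1$ as $k\to\infty$. They obtain $1-\delta=O(k^{-0.005})$, and $O(k^{-1/4})$ for totally singular spaces when $G$ is not linear.

In [FG18] they extend the bound 0.016 to all transitive actions of large simple groups, proving the Boston–Shalev conjecture. To my knowledge these remain the best general bounds.

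Boston et al. [Bo] suggested that $\delta\ge2/7$ always holds. Burness observed that the Tits group has an action with $\delta=89/325<2/7$. Burness and Fusari [BF] proved $\delta\ge89/325$ for primitive actions with soluble stabilizers, and speculated that this holds in general. They also showed that the minimum of $\delta$ for $A_n$ tends to $1/e$. Limiting proportions of eigenvalue-free matrices were computed in [NP].

Put
$$\alpha=1-\frac{1+\log\log2}{\log 2}=0.086\ldots,\qquad \Phi(k)=k^{-\alpha}(1+\log k)^{-3/2}.$$
Eberhard, Ford and Green [EFG] proved that the proportion of $S_n$ fixing a $k$-set is $\asymp\Phi(k)$, uniformly for $1\le k\le n/2$. See [GS, Bu] for later work on permutations, and [EG] for related estimates for polynomials and conjugacy classes.

### New results

Let $\eta=\prod_{i\ge1}(1-2^{-i})=0.288788\ldots$. Let $r(q)$ be the limit as $n\to\infty$ of the proportion of regular semisimple elements in $Sp_{2n}(q)$; it is given by (6) below. Three families of actions are extremal:

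- **(E1)** $SL_n(2)$ on points or hyperplanes;
- **(E2)** $\Omega_{2n+1}(3)$ on an orbit of nondegenerate points;
- **(E3)** $Sp_{2n}(2)$ in a form action.

**Theorem 1.** *Outside (E1), all but finitely many primitive actions of finite nonabelian simple groups have $\delta>0.29$. In (E1), $\delta\to\eta$. Hence, over all transitive actions,*
$$\liminf_{|G|\to\infty}\delta(G,\Gamma)=\eta>2/7 .$$

**Theorem 2.** *Outside (E2) and (E3), all but finitely many primitive or subspace actions of finite simple groups of Lie type have $\rho>0.1746$. In (E2), $\rho\to r(3)/2$, and in (E3), $\rho\to r(2)/2$. Hence*
$$\liminf_{|G|\to\infty}\rho(G,\Gamma)=\begin{cases}r(3)/2=0.1744\ldots&\text{over subspace actions,}\\ r(2)/2=0.1422\ldots&\text{over all transitive actions.}\end{cases}$$

**Theorem 3.** *In every subspace action, $1-\delta=O(\Phi(k))$. If the spaces are totally singular and $G$ is not linear, then $1-\delta=O(k^{-1/2})$. Both bounds are best possible: $1-\delta\asymp\Phi(k)$ for $PSL_n(q)$, and $1-\delta\asymp k^{-1/2}$ for $PSp_{2k}(q)$ on totally singular $k$-spaces. All implied constants are absolute.*

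Theorems 2 and 3 sharpen the two parts of the main theorem of [FG17]. We do not determine the finitely many exceptions in Theorem 1, so the bound $89/325$ is established only for large groups.

## 2. Random tori

### 2.1. Two standard lemmas

Let $\mathbf G$ be a connected reductive group in characteristic $p$, with Steinberg endomorphism $F$ and Weyl group $W$. Let $\sigma$ be the induced diagram automorphism. The classes of maximal tori $T_w$ of $\mathbf G^F$ correspond to the $W$-classes of elements $w\in W\sigma$. Write $g_s$ for the semisimple part of $g$.

The following is a probabilistic form of a known identity; compare [Le].

**Lemma 2.1.** *Choose uniformly, in turn, $w\in W\sigma$, then $t\in T_w$, then a unipotent $v\in C^\circ_{\mathbf G}(t)^F$. The conjugacy class of $g=tv$ is distributed as that of a uniform element of $\mathbf G^F$.*

*Proof.* Let $s\in\mathbf G^F$ be semisimple and put $\mathbf C=C^\circ_{\mathbf G}(s)$. The elements with semisimple part $s$ correspond to the unipotent elements of $\mathbf C^F$. The $F$-stable maximal tori containing $s$ are those of $\mathbf C$. By two theorems of Steinberg [Ca, 3.4.1, 6.6.1], both sets have size $|\mathbf C^F|_p^2$. So for every class function $\psi$,
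$$\sum_g\psi(g_s)=\sum_{\mathbf T}\sum_{t\in\mathbf T^F}\psi(t).$$
There are $|\mathbf G^F|/(|T_w||C_W(w)|)$ tori of type $w$, and the lemma follows. ∎

**Lemma 2.2.** *If $g_s$ lies in an $F$-stable parabolic subgroup $\mathbf P$, then $g$ lies in a conjugate of $\mathbf P$ by an element of $C^\circ_{\mathbf G}(g_s)^F$.*

*Proof.* Put $\mathbf C=C^\circ_{\mathbf G}(g_s)$. Then $\mathbf P\cap\mathbf C$ is an $F$-stable parabolic subgroup of $\mathbf C$, so it contains a Sylow $p$-subgroup of $\mathbf C^F$. ∎

### 2.2. Classical groups

We distinguish five types.

| Type | L | U | B | C | D |
|---|---|---|---|---|---|
| $\widehat G$ | $GL_n(q)$ | $GU_n(q)$ | $SO_{2n+1}(q)$, $q$ odd | $Sp_{2n}(q)$ | $SO^\pm_{2n}(q)$, $n\ge4$ |

Here $SO$ denotes the rational points of the connected group. Let $G_0\le\widehat G$ be the subgroup $SL$, $SU$, $Sp$ or $\Omega$. Proportions in $G$ may be computed in $G_0$. The index $|\widehat G:G_0|$ is prime to $q$ and at most $q+1$. It is at most 2 in types B, C, D. Put $f=\gcd(2,q-1)$.

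The tori are as follows (see [FG17, §5]). We view $w$ as a uniform permutation of $n$ letters whose cycles $c$ carry signs $s(c)=\pm1$:

- in type L all signs are $+$;
- in type U, $s(c)=(-1)^{|c|}$;
- in types B and C the signs are independent and uniform;
- in type D they are uniform subject to their product being the type of $V$.

Let $\xi$ be the product of the signs.

We have $T_w=\prod_cT_c$, where $T_c$ is cyclic of order $q^{|c|}-s(c)$ and acts on a summand $V_c$ of $V$. This summand has dimension $|c|$ in types L, U and $2|c|$ otherwise. Outside type L the summands are nondegenerate and mutually orthogonal. In types B and D, $V_c$ has type $s(c)$. In type B there is an additional fixed line $L_0$, whose two possible isometry types correspond to the two values of $\xi$. We scale the form so that this correspondence is independent of $n$.

Each $T_c$ maps onto $\widehat G/G_0$, by the determinant or spinor norm. So we pass from $\widehat G$ to $G_0$ by conditioning on $t\in G_0$, and **this conditioning does not change the distribution of $w$**.

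Let $\chi$ be the characteristic polynomial of $t$, divided by $z-1$ in type B. All polynomials below are monic with nonzero constant term. Let $h^*$ be the dual of $h$, obtained by replacing each root $x$ by $x^{-1}$, or by $x^{-q}$ in type U. Then $\chi$ is a product of *atoms*, defined as follows.

- In type L the atoms are the irreducible polynomials. They are *ordinary*, of sign $+$.
- In the other types, the ordinary atoms of sign $+$ are the products $hh^*$ with $h\ne h^*$ irreducible. Those of sign $-$ are the self-dual irreducible polynomials, excluding $z\pm1$ in types B, C, D.
- In types B, C, D there are also the $f$ *special* atoms $(z\pm1)^2$.

The *rank* $|E|$ of a product $E$ of atoms is $\deg E$ in types L, U and $\frac12\deg E$ otherwise. The sign of a product of ordinary atoms is the product of their signs.

Let $M_\phi$ be the multiplicity of the atom $\phi$ in $\chi$. The element $g$ is regular semisimple exactly when $t$ is regular. This means that all $M_\phi\le1$, with no special atom in type C and no $(z-1)^2$ in type B. Call $t$ *separable* if $\chi$ is squarefree. In types L, U, C this is equivalent to regularity.

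Give a cycle $c$ the *label* $(\phi,j)$ if $t$ has characteristic polynomial $\phi^j$ on $V_c$. Suppose $|c|=j|\phi|$. In types L and U, exactly $|\phi|$ elements of $T_c$ give this label. In the other types, an ordinary atom of sign $s$ arises from $2|\phi|$ elements if $s(c)=s^j$, and from none otherwise. A special atom arises from one element.

Since the labels partition $T_c$, taking logarithms gives the following products over ordinary atoms:
$$Z(u):=\prod_\phi(1-u^{|\phi|})^{-1}=\frac{1-u}{1-qu}\ \ (\mathrm L),\quad\frac{1+u}{1-qu}\ \ (\mathrm U),\quad\frac{(1-u)^f}{1-qu}\ \ (\mathrm{B,C,D}),\tag{1}$$
$$\prod_\phi\bigl(1-s(\phi)u^{|\phi|}\bigr)^{-1}=1-u\quad(\mathrm{B,C,D}).\tag{2}$$

For an ordinary atom write $Q=q^{|\phi|}$ and $s=s(\phi)$. Define
$$\lambda_{\phi,j}=\frac1{j(Q^j-s^j)}\ \ (\phi\text{ ordinary}),\qquad \lambda_{\phi,j}=\lambda_j^++\lambda_j^-\ \ (\phi\text{ special}),\qquad\lambda_j^\pm=\frac1{2j(q^j\mp1)}.$$
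Define a weight $a$ on products of atoms, multiplicative over distinct atoms, by
$$\sum_ma(\phi^m)u^m=\exp\Bigl(\sum_j\lambda_{\phi,j}u^j\Bigr).$$
The cycle index of $S_n$ gives, in $\widehat G$ and for $|E|=n$,
$$\mathbb P(\chi=E)=a(E)\ \ (\mathrm{L,U,B,C}),\qquad \mathbb P(\chi=E)\le2a(E)\ \ (\mathrm D).\tag{3}$$

### 2.3. The limit model

In the *limit model*, the numbers of cycles with label $(\phi,j)$ are independent Poisson variables with means $\lambda_{\phi,j}$. For special atoms these split by sign into independent Poisson variables with means $\lambda_j^\pm$. In types B and C, $\xi$ is a further independent uniform sign. In particular the $M_\phi$ are independent, as is familiar from cycle indices [Fu].

**Lemma 2.3.** *Fix the type, $q$ and $\ell$, and let $n\to\infty$. For both $\widehat G$ and $G_0$, the following data converge jointly in distribution to those of the limit model:*

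- *the numbers of cycles of each sign and each label $(\phi,j)$ with $|\phi|\le\ell$;*
- *the indicator that $t$ is regular;*
- *the sign $\xi$, in types B and C.*

*Proof.* Call a cycle *bad* if its label has $j>1$, or has a special atom, or is shared with another cycle. The first two conditions hold for $O(q^{\lfloor d/2\rfloor})$ elements of $T_c$, where $d=|c|$. Two given $d$-cycles share a label with probability $O(dq^{-d})$. The expected numbers of $d$-cycles and of pairs of $d$-cycles are at most $1/d$ and $1/d^2$. Hence, in $\widehat G$ and in the limit model,
$$\mathbb E(\text{number of bad }d\text{-cycles})=O(q^{-\lceil d/2\rceil}).\tag{4}$$
So for $m\ge\ell$, the first two items are determined by the cycles of length at most $m$, except with probability $O(q^{-m/2})$.

The numbers of cycles of lengths $d\le m$ converge to independent Poisson variables with means $1/d$ [SL]. The cycle containing the letter 1 is longer than $m$ with probability $1-m/n$. When it is, its sign makes $\xi$ uniform, or in type D absorbs the constraint on the signs. Its coordinate in $T_w$ makes the coset $tG_0$ uniform, independently of $w$ and the other coordinates.

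Thus the labelled short cycles and $\xi$ have the stated limit, also after conditioning on $t\in G_0$. This event has fixed positive probability, so we may let $m\to\infty$. ∎

## 3. Proof of Theorem 3

Let *Case I* be that of type L or of nondegenerate spaces. Here put $j=k$ in types L, U and $j=\lfloor k/2\rfloor$ otherwise, so that $j\le n/2$. Let *Case II* be that of totally singular spaces outside type L. Here put $j=2k$ in type U and $j=k$ otherwise.

Write $\chi=E_0E_1$, where $E_1$ is the product of the ordinary atoms of multiplicity exactly one. Put $b=|E_0|$.

**Lemma 3.1.** *If $g$ fixes a member of $\Gamma$, then some set of atoms of $E_1$ has total rank in $[j-b,j]$. In Case II these atoms can be taken positive.*

*Proof.* Let $h$ be the characteristic polynomial of $g$ on the fixed subspace.

In Case I, $h$ is self-dual unless the type is L. So $\gcd(h,E_1)$ is a product of atoms. The remaining factor of $h$ divides $E_0$, or $(z-1)E_0$ in type B. Now compare degrees.

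In Case II, $hh^*$ is a product of atoms of rank $j$ dividing $\chi$. Negative atoms occur in it to even powers. Take $\gcd(hh^*,E_1)$. ∎

Let $A(m,i)$ be the probability that a random permutation of $m$ letters has a set of cycles of total length $i$, all positive in Case II. Signs are assigned as in §2.2, without the constraint in type D. Put $\Psi(x)=\Phi(x)$ in Case I and $\Psi(x)=x^{-1/2}$ in Case II, with $\Psi(x)=1$ for $x<1$.

In Case I, [EFG] gives $A(m,i)\ll\Psi(\min(i,m-i))$. In Case II, a union bound over $i$-sets gives $A(m,i)\le A(i,i)$. Moreover $A(i,i)=4^{-i}\binom{2i}i$ in types B, C, D. In type U it is $2^{-i}\binom i{i/2}$ for even $i$ and zero for odd $i$. Thus $A(m,i)\ll\Psi(i)$ in Case II.

Let $\gamma_b$ be the sum of $a(E_0)$ over all possible $E_0$ of rank $b$. The series $\sum\gamma_bu^b$ is a product over atoms. At $u=2^{1/4}$, a special atom contributes $1+O(1/q)$. An ordinary atom of rank $d$ contributes $1+O((u/q)^{2d})$, since multiplicity one is omitted. There are $O(q^d)$ atoms of rank $d$, so the product is $1+O(1/q)$. Therefore
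$$\gamma_b\ll q^{-1}2^{-b/4}\qquad(b\ge1).$$

For separable elements, atoms correspond to cycles. By (3), the total weight of the $E_1$ of rank $n-b$ having a suitable divisor of rank $i$ is therefore at most $A(n-b,i)$. Hence the probability in $\widehat G$ that $b\ge1$ and $g$ fixes a member of $\Gamma$ is at most
$$2\sum_{b\ge1}\gamma_b\sum_{i=j-b}^jA(n-b,i)\ll q^{-1}\sum_{b\ge1}2^{-b/4}(b+1)\Psi(j-b)\ll q^{-1}\Psi(k).$$
The last step uses $\Psi(j-b)\ll(b+1)\Psi(k)$. Passing to $G_0$ costs a factor of at most $q+1$.

If $b=0$, then $w$ itself must have a suitable set of cycles of total length $j$. In $G_0$ this has probability at most $2A(n,j)\ll\Psi(k)$. This proves the upper bounds.

Conversely, in type L, if $w$ fixes a $k$-set then $t$ fixes a $k$-space. By Lemma 2.2, so does $g$. Thus $1-\delta\ge A(n,k)\gg\Phi(k)$. Likewise, in $Sp_{2k}(q)$ the element $g$ fixes a totally singular $k$-space whenever all cycles of $w$ are positive. This has probability $4^{-k}\binom{2k}k\gg k^{-1/2}$. ∎

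## 4. Subspace and form actions

In §§4.1–4.5 we fix $q$, $k$ and the isometry type of the subspaces (or the type of the forms), and let $n\to\infty$.

An invariant $k$-space involves only atoms of rank at most $2k$, and possibly $L_0$. So the conditional probability, given $(w,t)$, that $g$ fixes a member of $\Gamma$ depends only on the data in Lemma 2.3 with $\ell=2k$. The same holds for form actions; see §4.5. Hence $\delta$ and $\rho$ converge, and their limits agree for $\widehat G$ and $G$. Denote the limits by $\delta_\infty$ and $\rho_\infty$. We compute them in the limit model.

We use Harris's inequality [Ha]: if $A_1,\dots,A_N$ are increasing events in independent random variables, then
$$\mathbb P(\text{no }A_i\text{ occurs})\ge\prod_i(1-\mathbb P(A_i)).$$

### 4.1. Preliminary estimates

We have $\mathbb P(M_\phi=0)=\exp(-\sum_j\lambda_{\phi,j})$ and $\mathbb P(M_\phi=1)=\lambda_{\phi,1}\mathbb P(M_\phi=0)$. Expanding geometric series gives
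$$\mathbb P(M_\phi=0)=\begin{cases}\prod_{i\ge1}(1-s^{i-1}Q^{-i})&\phi\text{ ordinary},\\ \kappa(q):=\prod_{i\ge1}(1-q^{1-2i})&\phi\text{ special}.\end{cases}\tag{5}$$
For $s=-1$, pairing the factors after the first shows that this is at least $1-1/Q$. Also $\kappa(2)\ge\frac12(1-\frac16)=\frac5{12}$ and $\kappa(q)\ge1-q/(q^2-1)$. In particular $\kappa(3)\ge\frac58$.

The probability that $t$ is separable is known ([Fu, FNP]; see [FG17, §7]). It is $1-1/q$ in type L, $r_U(q)$ in type U, and $r(q)$ in types B, C, D, where
$$r_U(q)=\Bigl(1+\frac1q\Bigr)\prod_\phi\Bigl(1-\frac2{Q(Q+1)}\Bigr),\qquad r(q)=\Bigl(1-\frac1q\Bigr)^f\prod_\phi\Bigl(1-\frac2{Q(Q+1)}\Bigr).\tag{6}$$
These products are over the negative atoms of types U and C respectively.

In type C there are at most $q^d/2d$ negative atoms of rank $d$. So the factors of rank greater than $m$ have product at least $1-\sum_{d>m}1/(d(q^d+1))$. In type U the corresponding bound is $1-\sum_{d>m,\ d\text{ odd}}2/(dq^d)$. Taking $m=0$ and $m=1$ respectively gives
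$$r(q)\ge(1-1/q)^{f+1},\qquad r_U(q)>\tfrac12\qquad(q\ge3).\tag{7}$$
In particular $r(q)>\frac12$ for $q\ge4$.

In type C, the numbers of negative atoms of ranks $1,2,\dots$ begin $1,1,1,2,3,5$ for $q=2$, and $1,2,4,10,24$ for $q=3$. In type U with $q=2$, the numbers of ranks $1,3,5,7,9$ are $3,2,6,18,56$. The resulting partial products are $0.2850\ldots$, $0.3490\ldots$ and $0.4142\ldots$. With the tail bounds, they give
$$r(2)>0.284,\qquad0.348<r(3)<0.3491,\qquad r_U(2)>0.414.\tag{8}$$
(We do not use the decimal bounds in [FG17, Theorem 7.11(2)]. Those for $q=5,7,9$ exceed $(1-1/q)^2$, and so are incompatible with (6).)

Conditional on separability, the ordinary atoms occur independently, with probabilities
$$\pi(\phi)=\frac{\lambda_{\phi,1}}{1+\lambda_{\phi,1}}=\frac1{Q+1-s}\le q^{-|\phi|}.\tag{9}$$
Extend $\pi$ multiplicatively to squarefree products.

Finally, outside type L, a semisimple element fixing a totally singular $k$-space $Y$ also fixes a nondegenerate $2k$-space, of plus type in the orthogonal case. Indeed, take the perpendicular space of an invariant complement to $Y$ in $Y^\perp$. So lower bounds for $\rho_\infty$ on nondegenerate spaces imply those on totally singular spaces.

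### 4.2. Derangements in types L, U, C

**Proposition 4.1.** *For subspace actions of types L, U, C we have $\delta_\infty\ge8/27>0.29$, except in (E1), where $\delta_\infty=\eta$.*

*Proof.* **Nondegenerate spaces.** Let $H$ be the stabilizer in $\widehat G$ of $Y\in\Gamma$. It is the product of the isometry groups of $Y$ and $Y^\perp$. Let $X$ count fixed points on $\Gamma$. Double counting gives
$$\mathbb P_{\widehat G}(X\ge1)=\mathbb E_{H}(1/X).$$
An element of $H$ has $X\ge2$ whenever its component on $Y^\perp$ fixes a nondegenerate $k$-space. Letting $n\to\infty$ gives $1-\delta_\infty\le1-\frac12(1-\delta_\infty)$. Thus $\delta_\infty\ge\frac13$.

**Totally singular spaces.** Let $\mathcal E$ be the set of polynomials $h$ in type L, or $hh^*$ in types U and C, with $\deg h=k$. If $g$ fixes a member of $\Gamma$, then some $E\in\mathcal E$ divides $\chi$.

Conversely, suppose that $h$, respectively $hh^*$, divides $\chi$. Then $t$ fixes a member of $\Gamma$ on which it has characteristic polynomial $h$. To see this, work one atom at a time: the centralizer of $t$ on the corresponding summand is linear, unitary or symplectic, and in the last two cases the Witt index is half the dimension, rounded down. By Lemma 2.2, $g$ also fixes such a member.

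Distinct $E$ give distinct fixed subspaces. Since the mean number of fixed points is 1,
$$\sum_{E\in\mathcal E}\mathbb P(E\text{ divides }\chi)\le1.$$
Suppose every term is at most $\frac13$. Since $1-x\ge(2/3)^{3x}$ on $[0,\frac13]$, Harris's inequality gives $\delta_\infty\ge8/27$.

We now bound the terms using (5).

- Negative atoms occur in $E$ to even powers, and $\mathbb P(M_\phi\le1)\ge(1-\frac1Q)(1+\frac1{Q+1})\ge\frac23$.
- A positive atom with $Q\ge4$ has $\mathbb P(M_\phi\ge1)\le\frac1{Q-1}\le\frac13$.
- Positive atoms with $Q\le3$ exist only in type L. For $Q=3$ we have $\mathbb P(M_\phi=0)\ge\frac59$ and $\mathbb P(M_\phi\ge2)\le\frac16$. For $Q=2$, the values $0,1,2$ have probabilities $\eta,\eta,\frac23\eta$, so $\mathbb P(M_\phi\ge3)<\frac13$.
- A special atom has $\mathbb P(M_\phi\ge1)\le\frac4{15}$ for $q\ge4$, and $\mathbb P(M_\phi\ge1)\le\frac38$ for $q=3$. For all $q$ it has $\mathbb P(M_\phi\ge2)\le\frac{11}{36}$.

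By independence, every term is at most $\frac13$ except in the following cases, which we evaluate directly.

| Type, $q$, $k$ | $\delta_\infty$ |
|---|---|
| L, 2, 1 | $=\eta$ |
| L, 2, 2 | $\ge2\eta\cdot\frac23$ |
| L, 3, 1 | $\ge25/81$ |
| C, 2, 1 | $=\kappa(2)\ge5/12$ |
| C, 3, 1 | $=\kappa(3)^2\ge25/64$ |

All but the first exceed $8/27$. ∎

### 4.3. Regular semisimple derangements in types L, U, C

**Proposition 4.2.** *For subspace actions of types L, U, C we have $\rho_\infty>0.1746$.*

*Proof.* It suffices to treat Case I of §3. A separable element is a derangement if no product of atoms of rank $j$ divides $\chi$. Let $N_j$ be the number of squarefree products of ordinary atoms of rank $j$, so that $\sum N_ju^j=Z(u)/Z(u^2)$.

By (9) and Harris's inequality, the conditional probability of a derangement is at least $(1-q^{-j})^{N_j}$. This is at least $1/e$ when $N_j\le q^j-1$. Note that $1/(2e)>0.18$.

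*Type L.* Here $N_j\le q^j-q^{j-1}$, so $\rho_\infty\ge1/(2e)$.

*Type U.* For $j=1$ the conditional probability is exactly $(1-\frac1{q+2})^{q+1}$. By (1),
$$(1+u^2)\sum_jN_ju^j=\frac{(1+u)(1-qu^2)}{1-qu},$$
so $N_j\le q^j-q^{j-2}$ for $j\ge2$. Thus $\rho_\infty\ge1/(2e)$ for $q\ge3$, by (7). For $q=2$ the conditional probability is $27/64$ when $j=1$. When $j\ge2$ it is at least $(1-2^{-j})^{3\cdot2^{j-2}}\ge27/64$. Finally, $\frac{27}{64}\cdot0.414>0.1746$.

*Type C.* By (1), $N_j\le q^j(1-1/q)^f$. This gives $\rho_\infty\ge1/(2e)$ for $q\ge4$. For $q=3$, a union bound gives $\rho_\infty\ge\frac59r(3)>0.19$. For $q=2$ we have $N_j=(2^j-(-1)^j)/3\le\frac38\,2^j$ for $j\ge2$, and the unique ordinary atom of rank 1 has $\pi=\frac14$. So $\rho_\infty\ge\frac58r(2)>0.177$. ∎

### 4.4. Orthogonal groups

**Proposition 4.3.** *In types B and D we have $\delta_\infty>0.29$. We also have $\rho_\infty>0.29$, except possibly in these cases:*

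1. *type B, nondegenerate points, where $\rho_\infty=r(q)/2$;*
2. *type B, $q=3$, nondegenerate 2-spaces of minus type, where $\rho_\infty\ge\frac45r(3)$;*
3. *type D, $q=2$, nonsingular points, where $\rho_\infty\ge r(2)$.*

*Proof.* By §4.1 it suffices to treat nondegenerate spaces, since no exception concerns even-dimensional spaces of plus type.

Let $b_j^\epsilon$ be the sum of $\pi(E)$ over squarefree products $E$ of ordinary atoms with rank $j$ and sign $\epsilon$. We claim that
$$b_j^\epsilon\le\beta:=\tfrac12(1-1/q)^f\qquad(j\ge1).\tag{10}$$
By (1) and (2), the products of sign $\epsilon$, squarefree or not, have generating function $\frac12(Z(u)+\epsilon(1-u))$. For $j\ge2$ its coefficient is $\beta q^j$, so (9) gives the claim. For $j=1$ we have directly
$$b_1^\epsilon=\frac{q-f-\epsilon}{2(q+1-\epsilon)}\le\beta.$$
In particular $(b_1^+,b_1^-)$ is $(0,\frac14)$ for $q=2$ and $(0,\frac15)$ for $q=3$.

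**Separable elements.** For a product $E$ of ordinary atoms dividing $\chi$, put $V_E=\ker E(t)$. It has dimension $2|E|$, and its type is the sign of $E$. The invariant nondegenerate subspaces are the $V_E$ and, in type B, the $L_0\perp V_E$.

In type D with $k$ odd, all separable elements are derangements. So $\rho_\infty\ge r(q)$, which exceeds 0.29 for $q\ge3$.

In type B with $k=1$, a separable element is a derangement for exactly one value of $\xi$. Any other regular element acts as $-1$ on a nondegenerate 2-space, and so fixes points of both types. Hence $\rho_\infty=r(q)/2$.

In the remaining cases $j=\lfloor k/2\rfloor\ge1$. Given $\xi$, a fixed member of $\Gamma$ requires a divisor of rank $j$ and prescribed sign. So the separable elements contribute at least $r(q)(1-\beta)$. By (7) this exceeds 0.31 for $q\ge4$: check $q=4,5$ directly, and use $\frac12(6/7)^3$ for $q\ge7$.

**Further regular elements for $q\le3$.** Consider the regular elements whose only special atom is $(z+1)^2$. Let $\Pi$ be the corresponding 2-dimensional eigenspace. Those with $\Pi$ of type $\pm$ have probability $r(q)\lambda_1^\pm$. On this event the ordinary atoms still have the law (9).

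Let $q=2$, so that the type is D and $k=2j$. Let the spaces in $\Gamma$ have type $\epsilon$. Here $\beta=\frac14$, $\lambda_1^+=\frac12$ and $\lambda_1^-=\frac16$. A fixed member of $\Gamma$ has the form $V_E$ or $\Pi\perp V_E$, with prescribed rank and sign of $E$ in each case. For $j\ge2$ we get
$$\rho_\infty\ge r(2)\bigl((1-\beta)+\tfrac23(1-2\beta)\bigr)=\tfrac{13}{12}r(2)>0.3.$$
For $j=1$, allow only $\Pi$ of type $-\epsilon$. This gives
$$\rho_\infty\ge r(2)(1+\lambda_1^{-\epsilon})(1-b_1^\epsilon)\ge\tfrac98r(2)>0.3.$$

Let $q=3$. Here $\beta=\frac29$, $\lambda_1^+=\frac14$ and $\lambda_1^-=\frac18$.

- *Type D, $k=2j$.* Use the type of $\Pi$ opposite to that of the members of $\Gamma$. A fixed member has the form $V_E$ or $\Pi\perp V_E$ with $E\ne1$. This has conditional probability at most $2\beta$. Hence $\rho_\infty\ge r(3)(\frac79+\frac18\cdot\frac59)>0.294$.
- *Type B, $k=3$.* Given $\xi$, use the type of $\Pi$ for which $L_0\perp\Pi\notin\Gamma$. A fixed member then requires an ordinary atom of rank 1. This has probability $\frac15<2\beta$, so the same bound holds.
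- *Type B, $k\ge4$.* Use both types of $\Pi$. A fixed member is the sum of some $V_E$ and a subspace of $L_0\perp\Pi$, so $|E|\in\{j-1,j\}$. For one of these two ranks the latter subspace is $0$ or all of $L_0\perp\Pi$, and then the sign of $E$ is prescribed. The conditional probability is therefore at most $3\beta$. Hence $\rho_\infty\ge r(3)(\frac79+\frac38\cdot\frac13)>0.31$.
- *Type B, $k=2$, spaces of type $\epsilon$.* Separable elements give $\rho_\infty\ge r(3)(1-b_1^\epsilon)$.

This proves the assertions about $\rho_\infty$.

**Derangements in cases 1–3.** In case 3, elements without eigenvalue 1 give $\delta_\infty\ge\kappa(2)\ge\frac5{12}$.

In case 1, elements with no special atom contribute $\kappa(q)^2/2$. For $q\ge5$ this is at least $\frac12(19/24)^2>0.31$.

It remains to treat cases 1 and 2 for $q=3$. Consider the event that $-1$ is not an eigenvalue and the generalized 1-eigenspace of $g$ is a single Jordan block of size 3. Eight of the nine unipotent elements of $SO_3(3)$ are such blocks. So this event has probability
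$$\kappa(3)^2\cdot\tfrac38\cdot\tfrac89=\tfrac13\kappa(3)^2.$$
The block has no proper nonzero nondegenerate invariant subspace. In case 1 we obtain $\delta_\infty\ge\kappa(3)^2(\frac12+\frac13)>0.32$.

In case 2, take this event together with the event that there is no special atom. Require also that $z^2+1$, the only ordinary atom of rank 1, be absent. By (5), we obtain $\delta_\infty\ge\kappa(3)^2\cdot\frac43\cdot\frac23>0.34$. ∎

### 4.5. Form actions

**Proposition 4.4.** *In a form action, $\rho_\infty=r(q)/2$ and $\delta_\infty>0.29$.*

*Proof.* The quadratic forms with the given polarization form an affine space over a Frobenius twist of $V$. So an element $g$ without eigenvalue 1 fixes a unique form, which is also the unique form fixed by $t$. The torus $T_w$ fixes a form having type $s(c)$ on each $V_c$. Hence the unique form has type $\xi$.

Thus $\rho_\infty=r(q)/2$ and $\delta_\infty\ge\kappa(q)/2$. This suffices for $q\ge4$.

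In general, let $V_1$ be the generalized 1-eigenspace of $g$. The same argument shows that $g$ fixes a unique form on $V_1^\perp$. Its type is $\xi$ times the signs of the cycles with special label. In the limit model this type is uniform and independent of $g|_{V_1}$.

Now let $q=2$. Suppose that $g|_{V_1}$ is a single Jordan block of size $2m\ge4$. By (3), $a((z+1)^{2m})$ is the proportion of unipotent elements in $Sp_{2m}(2)$. The regular unipotent elements form a proportion $2^{-m}$ of that group [Ca, 5.1.9]. So our event has probability $\kappa(2)2^{-m}$.

Let $v$ be the nonzero fixed vector. Since the block has size at least 4, we can write $v=gy+y$ with $y\in(g-1)V=v^\perp$. Any invariant form $\mathcal Q$ then satisfies
$$\mathcal Q(v)=(gy,y)=(v,y)=0.$$
The only other invariant form is $\mathcal Q+(v,\cdot)$, whose Arf invariant differs from that of $\mathcal Q$ by $\mathcal Q(v)=0$. So all invariant forms have the same type. By the independence noted above, at least half of these elements are derangements. Therefore
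$$\delta_\infty\ge\tfrac12\kappa(2)\bigl(1+\tfrac14+\tfrac18+\tfrac1{16}\bigr)\ge\tfrac{115}{384}>0.29.\qquad∎$$

### 4.6. Uniformity

We use Dixon's bound [Di]: for $0<j<n$, at most $2/3$ of the elements of $S_n$ fix a $j$-set.

**Proposition 4.5.** *Among subspace and form actions, all but finitely many outside (E1) have $\delta>0.29$. All but finitely many outside (E2) and (E3) have $\rho>0.1746$. The limits in (E1)–(E3) are as stated in Theorems 1 and 2.*

*Proof.* The limits were found above. An infinite sequence of counterexamples has a subsequence of fixed type in one of three regimes.

*Both $q$ and $k$ are fixed* (or $q$ is fixed and the actions are form actions). Propositions 4.1–4.4, with (7) and (8), give a contradiction.

*$q$ is fixed and $k\to\infty$.* Then $\delta\to1$ by Theorem 3. The limiting proportion of regular semisimple elements exceeds 0.284, so $\liminf\rho>0.284$.

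*$q\to\infty$.* A uniform element of $G_0$ is separable with probability $1-O(1/q)$. This follows from (4) in types B, C, D, and from [GL] in types L, U. We show that separable elements with a fixed point have probability at most $2/3$. Take $j$ as in §3.

- If $0<j<n$, use Lemma 3.1 and Dixon's bound.
- If $j=n$, all cycles of $w$ must be positive. This has probability at most $\frac12$ in types U, B, C. In type D it has probability at most $2\cdot4^{-n}\binom{2n}n\le\frac{35}{64}$.
- If $j=0$ in type D, separable elements have no fixed points.
- If $j=0$ in type B, or in a form action, a fixed point requires a prescribed value of $\xi$.

Hence $\liminf\rho\ge\frac13$ in this regime. ∎

## 5. A bound for Weyl groups

**Proposition 5.1.** *Let $W$ be an irreducible Weyl group and $\sigma$ an automorphism of its Coxeter diagram. Let $R<W$ be a proper reflection subgroup, normalized by $\tau\in W\sigma$. Then the proportion $\mu$ of elements of $W\sigma$ that are $W$-conjugate into $R\tau$ is at most $29/42$.*

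*Proof.* We use two observations.

**(a)** If an element of $W\setminus R$ normalizes the set $R\tau$, then this set has at most $|W|/(2|R|)$ conjugates, and $\mu\le\frac12$. So we may assume that $-1\in R$ whenever $-1\in W$. We may also assume that $\tau\in R$ whenever $\sigma=1$.

**(b)** If $R$ has exactly three $W$-conjugates, then $\mu\le\frac23$. Indeed, $W$ is generated by involutions and so induces $S_3$ on the conjugates. Thus $W\sigma$ maps uniformly onto $S_3$, and the elements being counted have a fixed point.

In types ${}^2A_{n-1}$ and ${}^2E_6$, the element $w_0\sigma$ centralizes $W$, where $w_0$ is the longest element. Multiplying by it reduces these types to $\sigma=1$.

*Type $A_{n-1}$.* By (a), $\tau\in R$. As $R$ is a proper Young subgroup, Dixon's bound gives $\mu\le\frac23$.

*Types $B_n$, $C_n$, $D_n$, ${}^2D_n$.* The set $W\sigma$ projects uniformly onto $S_n$. If the image of $R$ is proper, apply type $A$. Otherwise, after conjugating by sign changes, $R$ contains $S_n$. Adjoining any further reflection to $S_n$ gives a group containing $W(D_n)$.

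In types $B_n$ and $C_n$ it follows that $R\le W(D_n)$, so $\mu\le\frac12$. In the other types $R=S_n$, whose normalizer in $W(B_n)$ is $\pm S_n$. Then all elements of $R\tau$, or all elements of $-R\tau$, have only positive cycles. Since $n\ge4$, we get $\mu\le2\cdot4^{-n}\binom{2n}n\le\frac{35}{64}$.

*Types $G_2$, ${}^2G_2$, ${}^3D_4$, ${}^2B_2$.* Here $-1\in R$. In the first three types, $R$ is of type $A_1\tilde A_1$ or $A_1^4$, and (b) applies. In ${}^2B_2$, $R$ would be generated by one class of reflections. This is impossible because $\tau$ interchanges the two classes.

For the remaining types we use the standard list of maximal reflection subgroups, given by the Borel–de Siebenthal algorithm (see [DL]).

| $W$ | Maximal reflection subgroups |
|---|---|
| $F_4$ | $B_4,\ C_4,\ A_2\tilde A_2$ |
| $E_6$ | $D_5,\ A_5A_1,\ A_2^3$ |
| $E_7$ | $D_6A_1,\ E_6,\ A_7,\ A_5A_2$ |
| $E_8$ | $D_8,\ E_7A_1,\ A_8,\ E_6A_2,\ A_4^2$ |

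*Types $F_4$, ${}^2F_4$.* There is a surjection $W\to S_3\times S_3$ sending long reflections to the first factor and short reflections to the second. The subgroups $W(B_4)$ and $W(C_4)$ are the preimages of $S_3\times S_2$ and $S_2\times S_3$. Since $-1\in R$, the group $R$ lies in a conjugate of one of them. So its image is $R_1\times R_2$ with some $|R_i|\le2$.

If $\sigma=1$, the $i$th component of an element being counted is not a 3-cycle. So $\mu\le\frac23$.

If $\sigma\ne1$, then $\tau$ interchanges the factors, so $|R_1|=|R_2|=2$. For $x\in R\tau$, the first component of $x^2$ normalizes $R_1$, and so is not a 3-cycle. For uniform $x\in W\sigma$ this component is uniform. Again $\mu\le\frac23$.

*Types $E_6$, $E_7$, $E_8$.* As $\tau\in R$, we may enlarge $R$ to a maximal reflection subgroup. The subgroup $A_2^3$ is not self-normalizing, and the last three entries for each of $E_7$ and $E_8$ do not contain $-1$. Observation (a) handles these.

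Let $\Lambda$ be the root lattice. Recall that $W$ acts on $\Lambda/2\Lambda$, taken modulo its radical for $E_7$, as $O_6^-(2)$, $Sp_6(2)$ or $O_8^+(2)$. Each of the five remaining subgroups fixes a nonzero vector. This is the root of the factor $A_1$, or the vector $2e_1$ in the usual coordinates for $D_5$ and $D_8$.

In $Sp_6(2)$, separable elements fix no nonzero vector. By (3), their proportion is $\frac17+\frac19+\frac1{15}>\frac{13}{42}$.

In $O_6^-(2)$ or $O_8^+(2)$, let $X$ count the fixed nonzero vectors with a given value of the quadratic form. By Witt's theorem there is one orbit on these vectors. There are three orbits on ordered pairs: equal, distinct and orthogonal, and nonorthogonal.

On ordered triples there are seven orbits with a repeated entry. There are at most eight orbits of independent triples, and at most one of distinct vectors with sum zero. Thus
$$\mathbb EX=1,\qquad\mathbb EX^2=3,\qquad\mathbb EX^3\le16.$$
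The polynomial $(X-1)(X-6)(X-7)$ is nonnegative at positive integers. Hence
$$-42\,\mathbb P(X=0)\le\mathbb E(X^3-14X^2+55X-42)\le-13.$$
So $\mathbb P(X=0)\ge\frac{13}{42}$, as required. ∎

## 6. Proofs of Theorems 1 and 2

We use the classification of finite simple groups and three known results.

**(A)** [BF, Theorem A]. The minimum of $\delta$ over the transitive actions of $A_n$ tends to $1/e$.

**(B)** [FG18, Theorem 1.5], completed in [FG25]. In a simple classical group, the proportion of elements lying in a proper irreducible subgroup tends to 0 as the dimension tends to infinity. For $Sp_{2n}(q)$ with $q$ even, the subgroups of $O^\pm_{2n}(q)$ are excluded.

**(C)** [FG03, §§3–4]; see also [GM, §3.1]. Let $\mathbf G$ be simple and simply connected of bounded rank, and let $|\mathbf G^F|\to\infty$. All but a proportion $o(1)$ of the elements $g\in\mathbf G^F$ are regular semisimple and have the following property. Every maximal subgroup containing $g$ has the form $\mathbf K^F$, for a maximal closed $F$-stable subgroup $\mathbf K$ containing a maximal torus, and $g\in\mathbf K^\circ$ for every such $\mathbf K$ containing $g$.

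If $H\le M<G$, a derangement on $G/M$ is a derangement on $G/H$. So the statements about all transitive actions follow from those about primitive actions.

By Proposition 4.5, it remains to consider a sequence of primitive actions with $|G|\to\infty$, none equivalent to a subspace or form action. (In type L, duality identifies the actions on $k$-spaces and $(n-k)$-spaces.) By (A), we may assume that the groups are of Lie type. Passing to a subsequence, either the rank tends to infinity or the Lie type is fixed.

**Unbounded rank.** A reducible subgroup fixes a totally singular or nondegenerate subspace. So the point stabilizers are irreducible, and (B) gives $\delta\to1$. The proportion of regular semisimple elements has lower limit greater than 0.284, by §4.1 for fixed $q$ and by §4.6 for $q\to\infty$. Hence $\liminf\rho>0.284$.

**Fixed Lie type.** By (C), either $\rho\to1$, or along a subsequence the stabilizers have the form $\mathbf K^F$ described there. In the latter case it suffices to bound the proportion of regular semisimple elements conjugate into $(\mathbf K^\circ)^F$.

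Choose an $F$-stable maximal torus of $\mathbf K^\circ$, and let $R\le W$ be the Weyl group of $\mathbf K^\circ$. It is a reflection subgroup, whose reflections correspond to the roots of $\mathbf K^\circ/R_u(\mathbf K^\circ)$. It is proper, since otherwise this quotient would have all the roots of $\mathbf G$, forcing $\mathbf K=\mathbf G$.

The types of the $F$-stable maximal tori of $\mathbf K^\circ$ are represented by a coset $R\tau$, where $\tau\in W\sigma$ normalizes $R$. A regular semisimple element of $(\mathbf K^\circ)^F$ lies in one of these tori, and this is its unique maximal torus in $\mathbf G$. By Lemma 2.1 and Proposition 5.1, the conjugates of such elements form a proportion at most $29/42$ of $\mathbf G^F$. Therefore
$$\liminf\delta\ge\liminf\rho\ge\tfrac{13}{42}>0.3.$$

This proves the bounds in Theorems 1 and 2. The stated lower limits follow because $\eta<0.29$ and $r(2)/2<r(3)/2<0.1746$. ∎
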